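# The oracle complexity of Goldstein stationarity as a function of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many exact oracle queries a randomized algorithm needs to find a Goldstein stationary point of a Lipschitz function on $\mathbb R^d$. We treat both first-order and function-value oracles. The upper bounds hold for all parameters. The matching lower bounds hold once the parameters exceed a polylogarithmic threshold. The main algorithm extends the bisection line search of Kong and Lewis to arbitrary Lipschitz functions.

## 1. Introduction

Let $f:\mathbb R^d\to\mathbb R$ be $L$-Lipschitz with $f(0)-\inf f\le\Delta$. Let $\partial_\delta f(x)$ be the convex hull of the Clarke subgradients at points within distance $\delta$ of $x$. The point $x$ is *$(\delta,\epsilon)$-stationary* if $\operatorname{dist}(0,\partial_\delta f(x))\le\epsilon$ [Gol].

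A value oracle returns $f(x)$. A first-order oracle also returns $\nabla f(x)$ when it exists. Let $\mathsf Q_0$ and $\mathsf Q_1$ be the least numbers of queries to these oracles with which a randomized algorithm finds a $(\delta,\epsilon)$-stationary point of every such $f$ with probability $2/3$. By scaling, they depend only on $d$ and
$$\kappa=L/\epsilon\ge2,\qquad M=\Delta/(\delta\epsilon)\ge1 .$$

### Previous results

* $\mathsf Q_1=\tilde O(M\kappa^2)$, by Zhang et al. [ZLJSJ] and Davis et al. [DDLPY]. Cutkosky, Mehta and Orabona [CMO] removed the logarithm.
* Davis et al. asked how much better one can do in low dimension. They proved $\mathsf Q_1=\tilde O(M\kappa d)$, and obtained $\tilde O(Md)$ for weakly convex functions.
* $\mathsf Q_0=O(Md\kappa^2)$, by Kornowski and Shamir [KS].
* Kornowski [Kor] proved the first-order lower bound $\Omega(M\kappa^2)$ for zero-respecting algorithms, in dimension $\Theta(M\kappa^2)$ and for $M\lesssim\kappa^2$.
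* Xia and Yuan [XY] proved $\mathsf Q_0=\Omega(d\min\{M,\kappa^2\})$ when $d$ exceeds $\min\{M,\kappa^2\}$ by a logarithmic factor. They list determining $\mathsf Q_0$ as an open problem.

Randomization is essential, since deterministic algorithms need exponentially many queries in $d$ [Det].

### New results

Put $\lambda=\lceil C_0\log(d\kappa M)\rceil$, where $C_0$ is a sufficiently large absolute constant. Tildes hide fixed powers of $\lambda$.

**Theorem 1.** For all parameters, $\mathsf Q_1=\tilde O(M\kappa\sqrt d)$ and $\mathsf Q_1\le\mathsf Q_0=\tilde O(Md^2)$.

**Theorem 2.** If $\min\{d,\kappa,M\}\ge\lambda^{100}$, then
$$\boxed{\ \mathsf Q_1=\tilde\Theta\big(M\min\{\kappa^2,\ \kappa\sqrt d,\ d^2\}\big),\qquad \mathsf Q_0=\tilde\Theta\big(Md\min\{\kappa^2,\ d\}\big).\ }$$

For fixed $d,L,\Delta$, Theorem 1 improves the general rate from $\tilde O(\delta^{-1}\epsilon^{-2})$ to $\tilde O(\delta^{-1}\epsilon^{-1})$, using values only. The lower bounds in Theorem 2 apply to all randomized algorithms. They show that the weakly convex rate $\tilde O(Md)$ does not extend to Lipschitz functions. They also show that gradients save at most logarithmic factors when $d\le\kappa^{2/3}$.

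We count only queries, and we do not optimize powers of $\lambda$. We do not claim tightness below the threshold in Theorem 2.

### The idea

When a trial step fails to decrease $f$, Kong and Lewis [KL] bisect it using function values. They bound the length of this search by charging its steps to a one-dimensional budget, the concave deviation. For a general Lipschitz function that budget is infinite.

We keep their scheme and change the budget. We bisect with randomly displaced points, and restart whenever we find a chord of twice the current slope. This can happen only logarithmically often. Once it stops happening, the function agrees on most of a neighbourhood with one whose Lipschitz constant is comparable to the current slope. It is then nearly affine at most scales, and $\tilde O(d)$ values give a cutting plane. The last two steps draw on ideas of Preiss [Pre] and Dorronsoro [Dor].

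### Conventions and standard facts

We write $[x]_a^b$ for $x$ clipped to $[a,b]$. We take $C_0$ so large that $\lambda$ exceeds every absolute constant below, and $2^{\lambda/2}$ exceeds every fixed polynomial in $d,\kappa,M,\lambda$ below.

* **(F1)** A log-concave real random variable $\xi$ with mean 0 and variance 1 satisfies $P(\xi\le s)\le1-1/e+s$ for $s\ge0$ [LV].
* **(F2)** Every point $v$ of a convex body in $\mathbb R^d$ with centroid $u$ and covariance $\Sigma$ satisfies $|\Sigma^{-1/2}(v-u)|\le d+1$ [KLS].
* **(F3)** A *truncated Gaussian* is a standard Gaussian on an affine subspace, possibly a point, conditioned on a convex set. Such a vector $b$ satisfies $Ee^{\langle\theta,b-Eb\rangle}\le e^{|\theta|^2/2}$ [BL].
* **(F4)** If $Z\sim N(z,h^2I)$ and $|o|\le h$, then $Z$ and $Z+o$ are at total variation distance below $0.4$. By Cauchy–Schwarz, $P(Z+o\in A)\le\sqrt{e\,P(Z\in A)}$.

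## 2. Descent steps and the bound $M\kappa\sqrt d$

We use the cutting-plane framework of [DDLPY]. Call $u$ in the unit ball a *descent vector* at $x$ if
$$f(x-\tfrac\delta2u)\le f(x)-\delta\epsilon/8 .$$
It suffices to give a routine that finds a descent vector with probability $1/2$ whenever $x$ is not stationary. Repeat the routine $\lambda$ times, move if it succeeds, and otherwise output $x$. There are at most $8M$ moves.

Suppose $x$ is not stationary. Some unit vector $v^*$ has $\langle g,v^*\rangle\ge\epsilon$ on $\partial_\delta f(x)$. The ball $V$ of radius $1/(4\kappa)$ about $\frac34v^*$ lies in the unit ball, and
$$\langle g,v\rangle\ge\epsilon/2\qquad(g\in\partial_\delta f(x),\ v\in V).\tag{1}$$

**The gradient routine.** Let $\mu=N(0,I/d)$, and start with $K$ equal to the unit ball. Let $u$ be the barycentre of $\mu$ restricted to $K$. If $u$ is a descent vector, stop. Otherwise query
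$$g=\nabla f(x-\tfrac\delta2tu+\zeta),$$
with $t$ uniform in $[0,1]$ and $\zeta$ uniform in the ball of radius $\delta/(64\kappa)$. Intersect $K$ with $\{v:\langle g,v\rangle\ge\epsilon/2\}$ and repeat.

Integrating over $t$ gives $E\langle g,u\rangle\le\epsilon/4+\epsilon/16$. So $Y=(\epsilon/2-\langle g,u\rangle)_+$ has mean at least $\epsilon/8$. If $Y>0$, then (F1) and (F3) show that $-\log\mu(K)$ grows by at least
$$\max\{0.45,\ dY^2/(2L^2)\}\ge0.4\sqrt d\,Y/L .$$
The expected growth per iteration is therefore at least $\sqrt d/(20\kappa)$.

By (1), $K$ always contains $V$, and $-\log\mu(V)=O(d\log\kappa)$. The expected number of iterations is thus $O(\kappa\sqrt d\log\kappa)$. Truncating the routine and applying Markov's inequality proves the first bound of Theorem 1.

## 3. The bound $Md^2$

Put $n=d+1$ and $e_0=(1,0)\in\mathbb R\times\mathbb R^d$.

**Proposition 3.** Let $F:\mathbb R^n\to\mathbb R$ be $7\kappa$-Lipschitz with $F(e_0)-F(0)\ge1$. Call $b$ *admissible* if $|b|\le2n$ and $\partial_bF\le0$ almost everywhere within distance $1/2$ of $[0,e_0]$. Using $O(n\lambda^{13})$ values of $F$, one can compute $g=(g_0,g')$ such that, for each fixed admissible $b$,
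$$P\big(\langle g,b-e_0\rangle<|g'|/10\big)\ge1-e^{-\lambda}.$$

**Proof of Theorem 1 from Proposition 3.** Start with $K$ equal to the unit ball. Let $u$ and $\Sigma\preceq I$ be the centroid and covariance of $K$. If $u$ is not a descent vector, the proposition applies to
$$F(s,y)=2s-\frac8{\delta\epsilon}f\Big(x+\frac\delta2\big((s-1)u+\Sigma^{1/2}y\big)\Big).$$
For $v\in V\cap K$, the vector $b=(1,\Sigma^{-1/2}(v-u))$ is admissible by (1) and (F2). Give up if $g'=0$. Otherwise intersect $K$ with
$$\{v:\langle g',\Sigma^{-1/2}(v-u)\rangle\le|g'|/10\}.$$
By (F1), the volume shrinks by a factor at most $3/4$. After $T=O(d\log\kappa)$ cuts it is at most $\operatorname{vol}(V)/4$.

Take $v$ uniform in $V$, independent of the algorithm. With probability at least $1-Te^{-\lambda}$, either a descent vector is found, or all $T$ cuts are made and $v$ survives them. The second event has probability at most $1/4$. So the routine succeeds with probability at least $1/2$, using $\tilde O(d^2)$ values. ∎

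We now prove Proposition 3.

### 3.1 Estimating a gradient in a nearly affine window

The routine $\mathrm{Fit}(z,h,\tau)$ works with $\varphi(\xi)=F(z+h\xi)/h$ and two independent sets of $m=n\lambda^2$ standard Gaussian samples.

On the first set, choose an affine $\hat A$ minimizing the number of samples with $|\varphi-\hat A|>\tau$. Put $r=\varphi-\hat A$. On the second set, let $\hat p$ be the fraction of samples with $|r|<2\tau$. If $\hat p\ge3/4$, return
$$g=\hat p\,\nabla\hat A+\frac1m\sum_i[r(\xi_i)]_{-2\tau}^{2\tau}\,\xi_i .$$
Otherwise return $g=0$.

**Lemma 4.**

(a) Let $b$ be admissible, $\operatorname{dist}(z,[0,e_0])\le1/4$, $h\le2^{-3\lambda}$ and $\tau\ge1/(\lambda\sqrt n)$. Then $\langle g,b\rangle\le12\sqrt n\,\tau$ with probability $1-O(e^{-2\lambda})$.

(b) If some affine $A$ has $P(|\varphi-A|>\tau)\le0.01$, then with probability at least $0.9$ we have $\hat p\ge3/4$ and $|g-\hat p\nabla A|\le6\tau$.

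*Proof.* (a) Condition on $\hat A$. Put
$$p=P(|r|<2\tau),\qquad\beta=\langle\nabla\hat A,b\rangle,\qquad X=E\big([r]_{-2\tau}^{2\tau}\langle\xi,b\rangle\big).$$
Then $|X|\le4n\tau$. Gaussian integration by parts gives
$$X=E\big[1_{|r|<2\tau}(\partial_b\varphi-\beta)\big]\le-p\beta+14\kappa n\,P(|h\xi|>1/4)\le-p\beta+\tau .$$
Let $\hat X$ be the empirical version of $X$. By sub-Gaussian concentration, with the stated probability,
$$|\hat p-p|\le(n\lambda)^{-1/2},\qquad|\hat X-X|\le\sqrt n\,\tau .$$

We may assume $\hat p\ge3/4$. Then $p\ge1/2$, so $\beta\le10n\tau$, and $\langle g,b\rangle=\hat p\beta+\hat X$. If $\beta<-10n\tau$, this is negative. Otherwise it is at most $|\hat p-p||\beta|+\tau+\sqrt n\tau\le12\sqrt n\tau$.

(b) The sets $\{(\xi,y):|y-A'(\xi)|>\tau\}$, with $A'$ affine, have VC dimension $O(n)$. By uniform convergence, with probability $0.99$ we have $P(|r|>\tau)\le0.03$. Then $P(|A-\hat A|\le2\tau)\ge0.96$, which forces $|\nabla A-\nabla\hat A|\le2\tau$.

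With probability $0.99$, we also have $\hat p\ge3/4$, and the second sample matrix has operator norm at most $2\sqrt m$. The average in the definition of $g$ then has norm at most $4\tau$. ∎

### 3.2 Bisection with doubling

A *chord* $(a,h,w)$ is the segment from $a$ to $a+hw$. Its *slope* is $(F(a+hw)-F(a))/h$. At level $j$ we hold a chord of slope at least $D=2^j$. We start at level 0 with $(0,1,e_0)$. Put
$$\alpha=\lambda^{-2},\qquad N=n\lambda^9,\qquad N'=N+5\lambda,\qquad h_k=2^{-k}h .$$

**A trial.** Draw $t$ uniform in $[0,1]$ and independent standard Gaussians $\zeta,\xi_k$. Put $p(s)=a+h_\lambda\zeta+shw$ and $Z=p(t)$. Let $I_k$ be the dyadic interval of length $2^{-k}$ containing $t$. Evaluate the slopes of the following *candidates*, using only intervals inside $[0,1]$.

* For $1\le k\le N'$: the images under $p$ of $I_k$ and its two neighbours. These have direction $w$.
* For $2\lambda\le k\le N'$: the chords from $p(s_k^-)$ to $Z+\alpha h_k\xi_k$ and from there to $p(s_k^+)$. Here $s_k^\pm$ are the outer endpoints of the two neighbours. These chords have length parameters $|t-s_k^\pm|h\in[h_k,2h_k]$ and directions $w+\alpha\theta\xi_k$ with $|\theta|\le1$.

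The trial *succeeds* if some candidate has slope at least $2D$. That candidate becomes the chord at the next level.

**A probe.** Draw $t$ uniform in $[0,1]$, an integer $k$ uniform in $[3\lambda,3\lambda+N)$, and
$$z\sim N\big(a+thw,\ (h_\lambda^2-h_k^2)I\big).$$
Compute $g=\mathrm{Fit}(z,h_k,\tau)$ with $\tau=D/(\lambda\sqrt n)$. *Accept* $g$ if $\langle g,w\rangle\ge D/4$.

**The procedure.** Run trials until $\lambda^3$ consecutive trials fail. Then run $\lambda^2$ probes and output an accepted vector. Output 0 if none is accepted, or if level $\lambda$ is reached. The cost is $O(n\lambda^{13})$.

Except with probability $e^{-2\lambda}$, all standard Gaussians used for trials and probe centres have norm at most $\lambda\sqrt n$. On this event $|w|\le2\sqrt n$ throughout. Hence $D\le14\kappa\sqrt n$, and level $\lambda$ is never reached. Also, every probe centre is within $1/4$ of $[0,e_0]$.

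Call a chord *stable* if $|w|\le2\sqrt n$ and a trial succeeds with probability at most $1/\lambda$. The final chord is stable, except with additional probability $\lambda e^{-\lambda^2}$.

**Lemma 5.** Consider a trial from a stable chord, and let $S_k$ be the slope of $p(I_k)$.

(a) $P(S_k\ge D/2)\ge1/4$ for each $k\le N'$.

(b) With probability $1-O(1/\lambda)$,
$$|F(Z+\alpha h_k\xi_k)-F(Z)|\le4\lambda Dh_k\qquad\text{for all }2\lambda\le k\le N'-\lambda .$$

*Proof.* Given $\zeta$, the sequence $S_k$ is a martingale. Let $\sigma$ be the first $k<N'$ for which a half of $I_k$ has slope at least $2D$, and let $\sigma=N'$ if there is none. This is a stopping time. Stability gives $P(\sigma<N')\le1/\lambda$.

With probability $1-O(1/\lambda)$, the vector $\zeta$ is such that $\sigma>0$ and $S_0\ge0.9D$. For such $\zeta$, the martingale $2D-S_{k\wedge\sigma}$ is nonnegative and starts at no more than $1.1D$. Markov's inequality gives
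$$P(S_k\ge D/2)\ge4/15-O(1/\lambda),$$
which proves (a). Doob's inequality gives $P(\max_k|S_k|>\lambda D)=O(1/\lambda)$.

Thus the dyadic intervals of depth at most $N'$ with absolute slope above $\lambda D$ cover expected measure $O(1/\lambda)$. So do their concentric triples. With probability $1-O(1/\lambda)$, the point $t$ avoids all these triples, lies at distance at least $2^{1-2\lambda}$ from $\{0,1\}$, and the trial fails.

On this event, telescope along the left endpoints of $I_k,\dots,I_{N'}$, and use the Lipschitz bound inside $I_{N'}$. This gives
$$|F(p(s_k^\pm))-F(Z)|\le3\lambda Dh_k+h_k .$$
Since the trial fails,
$$F(p(s_k^+))-4Dh_k\le F(Z+\alpha h_k\xi_k)\le F(p(s_k^-))+4Dh_k .$$
Together these prove (b). ∎

**Lemma 6.** A probe from a stable chord is accepted with probability at least $1/6$.

*Proof. Step 1: a smaller Lipschitz constant.* Let $G$ be the set of points $y$ such that
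$$P_\xi\big(|F(y+\alpha h_k\xi)-F(y)|>4\lambda Dh_k\big)\le1/4\qquad(2\lambda\le k\le N'-\lambda).$$
Lemma 5(b) gives $P(Z\notin G)=O(1/\lambda)$.

Suppose $y,y'\in G$ and $|y-y'|\le\alpha h_k$. By (F4), some point has value within $4\lambda Dh_k$ of both $F(y)$ and $F(y')$. Choose the largest permitted $k$, and put $\ell=16\lambda^3D$. We obtain
$$|F(y)-F(y')|\le\ell|y-y'|+\ell h_{N'-\lambda}\qquad(y,y'\in G,\ |y-y'|\le\alpha h_{2\lambda}).$$

Realize $Z$ as the limit of a walk $z_\lambda=a+thw,\ z_{\lambda+1},\dots$ with independent increments $z_{k+1}-z_k\sim N(0,\frac34h_k^2I)$. Let $\mathcal F_k$ be generated by $t,z_\lambda,\dots,z_k$. Given $\mathcal F_k$, we have $Z\sim N(z_k,h_k^2I)$. We may take $z_k$ as the probe centre.

Let $G'=G\cap B(z_{3\lambda},\alpha h_{2\lambda}/2)$, and define
$$\tilde F(y)=\inf_{y'\in G'}\big(F(y')+\ell|y-y'|\big),$$
with $\tilde F=0$ if $G'$ is empty. This function is $\ell$-Lipschitz and determined by $\mathcal F_{3\lambda}$. It is within $\ell h_{N'-\lambda}$ of $F$ on $G'$, and $P(Z\notin G')=O(1/\lambda)$.

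*Step 2: most scales are nearly affine.* For $k\ge3\lambda$, let $W_j$ be the squared norm of the degree-$j$ Hermite component of $\xi\mapsto\tilde F(z_k+h_k\xi)/h_k$. Put
$$V_k=\sum_{j\ge1}W_j,\qquad R_k=\sum_{j\ge2}W_j .$$
The Gaussian Poincaré inequality gives $V_k\le\ell^2$. The law of total variance gives
$$E[V_{k+1}\mid\mathcal F_k]=4\sum_{j\ge1}\big(1-(3/4)^j\big)W_j\ge V_k+\tfrac34R_k .$$
Hence $\sum_kER_k\le\frac43\ell^2$. For the probe's random $k$, this gives $ER_k=O(\tau^2/\lambda)$.

Let $A$ be the best affine approximation to $\tilde F$ in $L^2(N(z_k,h_k^2I))$, and put
$$q=P\big(|F(Z)-A(Z)|>\tau h_k\ \big|\ k,\mathcal F_k\big).$$
Since $\ell h_{N'-\lambda}\le\tau h_k/2$, Step 1 and Chebyshev's inequality give $Eq=O(1/\lambda)$.

*Step 3: the slope survives.* Put $k'=k+\lceil\log_2(2\sqrt n)\rceil$. The endpoints of $p(I_{k'})$ differ from $Z$ by vectors of norm at most $h_k$ that are determined by $t$ and $k$. By (F4), with probability $1-O(\lambda^{-1/2})$ we have $|F-A|\le\tau h_k$ at both endpoints. In that case
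$$\langle\nabla A,w\rangle\ge S_{k'}-8\sqrt n\,\tau .$$
By Lemma 5(a), with probability at least $1/5$ we have both $q\le0.01$ and $\langle\nabla A,w\rangle\ge0.4D$. Lemma 4(b) then gives $\langle g,w\rangle\ge0.3D-12\sqrt n\tau\ge D/4$, with conditional probability at least $0.9$. ∎

The vector $w-e_0$ can be long. The next lemma shows that it is nearly orthogonal to the output.

**Lemma 7.** With probability $1-O(e^{-2\lambda})$, every probe satisfies $|\langle g,w-e_0\rangle|\le|g|/100$.

*Proof.* Draw the randomness for all levels in advance. A *history* specifies the final level, the trial and candidate chosen at each earlier level, and a probe number. There are at most $e^{\lambda^2}$ histories. Fix one, and follow its choices regardless of the slopes. Whether its candidates exist depends only on the variables $t$. We may assume the final level is positive, since otherwise $w=e_0$.

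Let $\xi^1,\xi^2,\dots$ be the at most $\lambda$ displacement vectors of the chosen candidates. Each new endpoint is a convex combination of the old endpoints plus the prescribed perturbations. By induction,
$$w=e_0+\alpha\sum_i\theta_i\xi^i,\qquad z=z^\circ+\alpha\sum_ic_i\xi^i,\qquad|\theta_i|\le1,\quad|c_i|\le2^{-2\lambda}.$$
The coefficients, the point $z^\circ$ and the other inputs of Fit are independent of the $\xi^i$.

If Fit were run at $z^\circ$, then conditionally on everything except the $\xi^i$, the product $\langle g,w-e_0\rangle$ would be a centred Gaussian of variance at most $\lambda^{-3}|g|^2$. The claim would then fail with probability $e^{-\Omega(\lambda^3)}$.

Now condition on everything except the vector $\zeta$ of the chosen level-0 trial. Both $z$ and $z^\circ$ are Gaussian with covariance $2^{-2\lambda}I$. When all $|\xi^i|\le\lambda\sqrt n$, their means differ by at most $2^{-\lambda}$. By (F4) and Jensen's inequality, the probability that these norm bounds hold and the claim fails at $z$ is still $e^{-\Omega(\lambda^3)}$. Take a union bound over histories. ∎

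**Proof of Proposition 3.** By Lemmas 4(a), 6 and 7, with probability at least $1-e^{-\lambda}$ the output satisfies
$$\langle g,b\rangle\le12D/\lambda,\qquad g_0\ge D/4-(|g_0|+|g'|)/100 .$$
The second inequality implies $g_0\ge D/5-|g'|/10$. Subtracting it from the first proves the proposition. ∎

## 4. A hard function

The lower bound uses a chain of hidden directions, as in [CDHS]. Each direction is concealed by a maximum of linear forms, as in [NY, ZO]. All links of the chain must share the same coordinates, because the chain may be much longer than $d$.

Fix integers $J=2^R$, $m$ and $k$ with $m\ge\lambda^{22}k$ and $Jm\le e^{\lambda/4}$. Put
$$\eta=\lambda^{-10},\quad\Gamma=\lambda^{11}\sqrt k,\quad\Lambda=\lambda\Gamma,\quad\rho=\lambda^{-5},\quad\gamma=\lambda^{-8}.$$
For $1\le i<J$, *block $i$* consists of independent vectors $a_{i1},\dots,a_{ik}\sim N(0,\frac kmI_m)$. Define
$$w_i=-\frac1k\sum_\beta a_{i\beta},\qquad h_i(z)=\max_\beta\langle a_{i\beta},z\rangle\ \ge-\langle w_i,z\rangle .$$
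By Gaussian tail bounds, with probability $0.99$ the draw is *regular*, meaning that
$$|a_{i\beta}|\le2\sqrt k,\qquad|\langle a_{i\beta},w_j\rangle+1_{i=j}|\le\eta\qquad\text{for all }i,j,\beta .$$
Averaging over $\beta$ then gives $|\langle w_i,w_j\rangle-1_{i=j}|\le\eta$.

The variable is $X=(t,z,y_0,\dots,y_{R-1})$, with $t\in\mathbb R$ and *registers* $z,y_l\in\mathbb R^m$.

**Gates.** Let $2^{\nu(i)}$ be the largest power of 2 dividing $i$. Put $I_0=(-\infty,2\lambda]$, and $I_l=[1,2\lambda]$ for $l\ge1$. Define
$$c_i=\Big(1+\frac{\nu(i)}\lambda\Big)(t-i)\quad(i\le J),\qquad b_l=8\big(|y_l|-\lambda^32^l\big),$$
$$g_{il}=2^l\Big(5\lambda-\lambda^4\operatorname{dist}\big(2^{-l}(t-i),I_l\big)\Big)-\langle w_i,y_l\rangle\quad(i<J,\ l\le\nu(i)),$$
$$W=\max\Big\{\max_lb_l,\ \max_{i<J}\min\{c_i,\max_lg_{il}\},\ c_J\Big\}.$$

**Terms in $z$.** Let $\psi(s)=\min\{s+0.2,\ 0,\ 30\Gamma(0.1-s)\}$. Let $\phi$ be the trapezoidal function equal to 1 on $[-0.1,0.3]$ and to 0 outside $[-0.2,0.4]$. Put $P_J=0$. For $i<J$, with an empty maximum read as 0, define
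$$H_i=h_i(z)-\eta|z|,\qquad P_i=\min\{H_i,\Gamma\}+\psi(t-i),$$
$$r_i=\Big[2\eta|z|-\max_{j>i,\,\beta}|\langle a_{j\beta},z\rangle|\Big]_0^{\eta|z|},\qquad\chi_i=\big[|\langle w_i,z\rangle|-r_i-1\big]_0^1,$$
$$S_i=-\big[\langle w_i,z\rangle+r_i+3\big]_0^{2r_i+6},\qquad T_i=\max\{S_i,\ 1-\Gamma^{\phi(t-i)}\}.$$
Finally, set
$$U=\max_{j\le J}\Big(P_j+\sum_{i<j}T_i\Big),\qquad\Pi=-\lambda^{-5}\sum_{i<J}\phi(t-i)\,\chi_i\,[\langle w_i,y_0\rangle]_{-\lambda^4}^{\lambda^4},$$
$$F=\max\{U,\Lambda W\}+\Pi+\lambda(|z|-1/\eta)_+-\lambda^3t .$$

Increasing $t$ lowers $F$, but gate $i$ blocks the way at $t=i$ unless the $y$ registers contain $w_i$. The term $\Pi$ points $y_0$ towards $w_i$, but only after $z$ correlates with $w_i$. The term $P_i$ points $z$ towards $w_i$ in a way that is expensive to read. The term $T_i$ gives the later terms of $U$ the same descent direction.

At each $t$, at most one $T_i$ is nonzero, and $1-\Gamma\le U\le\Gamma$. A term of $U$ with $j<J$ and $t\ge j+0.2$ is at most $-2\Gamma$, so it never attains the maximum.

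For $i<J$, call $X$ *$i$-blind* if every register $x$ satisfies
$$|\langle w_i,x\rangle|\le\eta|x|,\qquad|\langle a_{j\beta},x\rangle|\le\eta|x|\quad(j>i,\ \text{all }\beta).$$
This implies $|\langle w_j,x\rangle|\le\eta|x|$ for all $j\ge i$.

**Lemma 8.** At $i$-blind points, $W\ge\max_{j\ge i}c_j$. Moreover, at these points $F$ equals a function $F^{(i)}$ computed from $X$, the blocks before $i$, and the two numbers $h_i(\pm z)$.

*Proof.* Let $j\ge i$ maximize $c_j(t)$. If $j=J$, then $W\ge c_j$ by definition. Suppose $j<J$. Then $t-j\le2\lambda2^{\nu(j)}$, since otherwise the index $j+2^{\nu(j)}$ would give a larger value. So $2^{-l}(t-j)\in I_l$ for some $l\le\nu(j)$, and $c_j\le4\lambda2^l$.

If $|y_l|\le2\lambda^32^l$, then $g_{jl}\ge c_j$. Otherwise $b_l\ge c_j$. In both cases $W\ge c_j$. Consequently, every gate $j\ge i$ can be replaced by $c_j$ without changing $W$.

For $j\ge i$ we have $r_j=\eta|z|$ and $\chi_j=0$. For $j<i$, deleting the blocks after $i$ does not change $r_j$. This deals with $\Pi$ and with the $T_j$ for $j<i$.

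In $U$, delete the terms $i<j<J$, replace $T_j$ by 0 for $j>i$, and replace $T_i$ by $1-\Gamma^{\phi(t-i)}$. If $t\ge i+0.1$, this does not affect $F$, because $\Lambda W>\Gamma$.

If $t<i+0.1$, then $T_j=0$ for $j>i$, and the deleted terms are dominated by term $J$. The replacement of $T_i$ matters only when $t\ge i-0.2$. There $\psi(t-i)=0$ and
$$S_i=-\langle w_i,z\rangle-\eta|z|-3\le P_i ,$$
so $\max\{P_i,T_i\}$ is unchanged. ∎

Call $X$ *steep* if some unit vector $v$ has $\partial_vF\le-\gamma$ almost everywhere in $B(X,\rho)$.

**Lemma 9.** For a regular draw, $F$ is $\lambda^{17}\sqrt k$-Lipschitz, $F(0)-\inf F\le2\lambda^3J$, and every blind point is steep.

*Proof.* The function $W$ is $2\lambda^4$-Lipschitz, and the Lipschitz bound follows term by term. We have $F(0)=0$. For the gap, use $U\ge-2\eta|z|-6$ when $t\le J$, and $W\ge t-J$ when $t\ge J$.

Let $\mathcal B$ be the ball of radius $\rho$ about a blind point $X^0$. Say that $U$ is *active* where $U\ge\Lambda W$. Where $\Lambda W\ge U$, say that

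* $b_l$ is active if $b_l=W$;
* $g_{il}$ is active if $g_{il}=W\le c_i$;
* $c_i$ is active if $c_i=W$, and either $i=J$ or $c_i\le\max_lg_{il}$.

These active terms are at least $-1/\lambda$. Almost everywhere, the gradient of a finite max–min expression is that of an active term.

We construct a direction $(\dot t,\dot z,\dot y)$ of norm at most $\lambda/2$ along which $F$ has derivative at most $-\lambda^{-7}/2$ on $\mathcal B$.

*The component $\dot y$.* Let $A_l$ be the set of indices $i<J$ divisible by $2^l$ with $-1\le2^{-l}(t^0-i)\le2\lambda+1$. It has at most $3\lambda$ elements. Put
$$y_l^*=20\lambda2^l\sum_{i\in A_l}w_i,\qquad\dot y_l=\frac{y_l^*-y_l^0}{\max\{|y_l^0|,\ 4\lambda^32^l\}} .$$
Then $|y_l^*|\le120\lambda^22^l$ and $|\dot y_l|\le2$. Wherever $b_l\ge-1$ in $\mathcal B$, its derivative along $\dot y$ is at most $-1$.

Suppose a point of $\mathcal B$ satisfies $g_{il}\ge\max\{-1,b_l\}$ and $t-i\ge-1/2$. At that point,
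$$|y_l|\le2\lambda^32^l,\qquad\operatorname{dist}(2^{-l}(t-i),I_l)\le5/\lambda,\qquad\langle w_i,\dot y_l\rangle\ge\lambda^{-2}.\tag{2}$$
The first inequality follows from $g_{il}\ge b_l$, and the second then follows from $g_{il}\ge-1$. Hence $i\in A_l$. The third follows from $\langle w_i,y_l^*\rangle\ge10\lambda2^l$ and $\langle w_i,y_l^0\rangle\le6\lambda2^l$.

We will always have $|\dot t|\le\lambda^{-7}$. So each active $\Lambda b_l$ or $\Lambda g_{il}$ has derivative at most $-\Lambda\lambda^{-2}/2$. This dominates all other contributions below. The contribution of $\dot y$ to $\Pi$ is at most $4\lambda^{-5}$ in absolute value. It remains to treat points where $U$ or some $c_i$ is active.

*A contraction.* The ball meets the support of $\phi(t-i)$ for at most one $i$. Suppose $|z|>1/\eta$ on $\mathcal B$. Choose a point of $\mathcal B$, with $r_i>0$ if possible, and let $z'$ be its $z$ register. To *contract* means to take $\dot z=-z'/|z'|$.

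If $r_i(z')>0$, then $|\langle a_{j\beta},\dot z\rangle|\le2\eta$ for all $j>i$. Otherwise $r_i$ vanishes on $\mathcal B$. In both cases, along $\dot z$, the terms $r_i$, $T_i$ and $\Pi$ change at rates at most $4\eta$, $3$ and $3/\lambda$. The term $\lambda(|z|-1/\eta)_+$ decreases at rate at least $\lambda/2$. So contraction suffices whenever the $P_j$ in each maximizing term of $U$ grows at rate at most 4.

*Case A: $U$ is nowhere active.* Take $\dot t=-1/\Lambda$ and $\dot z=0$. Each $\Lambda c_i$ decreases at rate at least 1.

*Case B: no $c_i$ is active anywhere.* If $\partial_tT_i\le110\lambda$ on $\mathcal B$ for all $i$, take $\dot t=\lambda^{-7}$ and $\dot z=0$. Since $\psi'\le1$, the derivative of $F$ is at most $-\lambda^{-4}/2$.

Otherwise $\mathcal B$ contains a point with $t\ge i+0.3$ and $11<\Gamma^{\phi(t-i)}\le1-S_i\le2r_i+7$. There $r_i>2$, so $|z|>2/\eta$. Contract, with $\dot t=0$. Only terms $j>i$ can maximize $U$, and their $P_j$ grow at rate at most $3\eta$.

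*Case C: $U$ is active somewhere and some $c_i$ is active somewhere.* Then $|W|\le5/\lambda$ and $|t-i|\le0.1$ throughout $\mathcal B$. We have $i<J$, since otherwise Lemma 8 would give $W(X^0)\ge c_{J-1}(t^0)\ge0.9$.

Apply (2) where $c_i$ is active, with $l$ maximizing $g_{il}$. Its second inequality forces $l=0$. So the clipping of $\langle w_i,y_0\rangle$ is inactive on $\mathcal B$, and $\dot y$ contributes at most $-\lambda^{-7}\chi_i$ to $\Pi$.

On $\mathcal B$ we have $\phi(t-i)=1$, $\psi(t-i)=0$, and
$$U=\max\Big\{P_i,\ \max_{j>i}(P_j+T_i)\Big\},$$
which is $12\sqrt k$-Lipschitz there. Take $\dot t=-1/\Lambda$. This decreases $\Lambda c_i$ at rate at least 1. It contributes at most $\lambda^{-9}$ where $U$ is active. There are three subcases.

*C1: somewhere in $\mathcal B$, either $|z|\ge\Gamma$ or $H_i\ge\Gamma$.* Then $|z|>1/\eta$ on $\mathcal B$, and we contract. By homogeneity,
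$$\partial_{\dot z}H_j\le\big(6\rho\sqrt k-H_j(z)\big)/|z'| .$$
In the first alternative this is at most 4, since $H_j\ge-3|z|$. In the second, $U\ge\Gamma/2$ on $\mathcal B$. Maximizing terms then have $H_j\ge\Gamma/2$, so the bound is negative.

Outside C1, we have $P_i=H_i$ and $T_i=S_i$ on $\mathcal B$.

*C2: C1 fails and $\chi_i=1$ throughout $\mathcal B$.* Take $\dot z=0$. The decrease of $\Pi$ suffices.

*C3: C1 and C2 fail.* Then $|\langle w_i,z\rangle|\le\eta|z|+3$ on $\mathcal B$. Take $\dot z=w_i$. The term $\lambda(|z|-1/\eta)_+$ grows at rate at most $4\lambda^{-9}$. By regularity, $r_i$ and the $P_j$ with $j>i$ change at rate $O(\eta)$, while $P_i$ decreases at rate $1-O(\eta)$. The term $\Pi$ changes at rate $O(1/\lambda)$. This settles the points where $c_i$ is active.

Where $|\langle w_i,z\rangle|<r_i+3$, the term $T_i$ also decreases at rate $1-O(\eta)$, and hence so does $U$. At all other points $\chi_i=1$ locally, and $U$ grows at rate at most $O(\eta)$. There the derivative of $F$ is at most $-\lambda^{-7}+O(\lambda^{-9})$. ∎

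## 5. Each link of the chain is expensive

The next lemma appears, with the sharper bound $O(\log k)$, in recent work on exact-value convex optimization [ZO]. That paper also uses the posterior-mean argument that follows it. We include a short proof of the bound we need.

**Lemma 10.** Let $b_1,\dots,b_k$ be independent truncated Gaussians, and let $Y_\beta=\langle b_\beta,z\rangle$. Observe the least maximizing index $I$ and the value $Y_I$. Conditionally, the $b_\beta$ are again independent truncated Gaussians. The mean of $\sum_\beta b_\beta$ moves by $O(\lambda^3)$ in expected squared norm.

*Proof.* The winner is conditioned on a hyperplane. Each loser is conditioned on a halfspace, whose prior probability we write as $e^{-s_\beta}$. This proves the first claim.

*Losers.* By (F3), conditioning on an event of probability $q$ moves a mean by at most $\sqrt{2\log(1/q)}$. Apply this to the halfspace when $s_\beta\ge1/2$, and to its complement otherwise. The mean of loser $\beta$ moves by $O((s_\beta+1/k)\sqrt\lambda)$.

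Given its value, a fixed index wins with probability $e^{-\sum s_\beta}$. Hence $P(\sum_{\beta\ne I}s_\beta>x)\le ke^{-x}$. The losers therefore contribute $O(\lambda^3)$.

*Winner.* Fix $b=b_\beta$ with $Y=Y_\beta$ nonconstant. Let $\pi$ be the density of $Y$, and put $u(y)=E[b\mid Y=y]$. The density $\mu$ of $b$ satisfies
$$\sqrt{\mu(x)\mu(x')}\le\mu\big(\tfrac{x+x'}2\big)e^{-|x-x'|^2/8}.$$
Apply the Prékopa–Leindler inequality to $\mu e^{\langle\theta,\cdot\rangle}$ on the slice $Y=y$ and $\mu e^{-\langle\theta,\cdot\rangle}$ on the slice $Y=y'$. With $\theta=(u(y)-u(y'))/2$, Jensen's inequality gives
$$\sqrt{\pi(y)\pi(y')}\;e^{|u(y)-u(y')|^2/8}\le\pi\big(\tfrac{y+y'}2\big).$$
Multiply by $\sqrt{\pi(y)\pi(y')}\le(\pi(y)+\pi(y'))/2$ and integrate. Another use of Jensen's inequality gives $Ee^{|u(Y)-Eb|^2/8}\le2$. So the largest of the $k$ possible squared shifts has mean $O(\lambda)$. ∎

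A *$p$-oracle* returns $F(X)$, and independently with probability $p$ also returns $\nabla F(X)$. An algorithm is *diffuse* if, for each instance, each query has an absolutely continuous law. Put
$$q=\big\lfloor\lambda^{-24}k\min\{m,1/p\}\big\rfloor,\qquad 1/0=\infty .$$

**Lemma 11.** Suppose an algorithm makes at most $(J-1)q/2$ queries to a $p$-oracle, and either it is diffuse or $p=0$. With probability at least $3/4$, all its queries are steep.

*Proof. One block.* Consider $q$ adaptive rounds against a single block. In each round a player names a point $X$ and learns $h(\pm z)$ and the maximizing indices. With probability $p$, the player also learns the two maximizing vectors.

Write $a_\beta=\sqrt{k/m}\,b_\beta$, so that $w=-(km)^{-1/2}\sum_\beta b_\beta$. The posterior of the $b_\beta$ is always a product of truncated Gaussians. Revealing one $b_\beta$ moves its mean by at most $m$ in expected squared norm. By Lemma 10 and orthogonality of martingale increments, the final posterior mean $\hat w$ satisfies
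$$E|\hat w|^2\le\frac{2q}{km}\big(O(\lambda^3)+pm\big)=O(\eta^2/\lambda).$$

By Doob's inequality, all the posterior means have norm at most $\eta/2$, with probability $1-O(1/\lambda)$. By (F3), conditionally on the past, $w$ is sub-Gaussian about its mean with variance parameter $1/m$. So with probability at least $0.9$, every named register satisfies $|\langle w,x\rangle|\le\eta|x|$.

*The chain.* Simulate the algorithm in stages, continuing with dummy queries after it stops. In stage $i$, answer using $F^{(i)}$. End the stage at the first query having a register with $|\langle w_i,x\rangle|>\eta|x|$, and pass that query to the next stage.

Everything before stage $i$ is independent of block $i$. So, conditionally on the past, the stage answers at least $q$ queries with probability at least $0.9$. By Markov's inequality, with probability at least $0.8$, at least half the stages do so. All the algorithm's queries are then answered in stages $i<J$.

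Queries in stage $i$ are independent of the later blocks. For $j>i$, each inequality $|\langle a_{j\beta},x\rangle|\le\eta|x|$ therefore fails with probability at most $2e^{-\lambda^2/2}$. With probability $0.99$, for every $i$, all the algorithm's queries answered in stage $i$ are $i$-blind.

By Lemma 8, the simulated values are then the true ones. The gradients of $F$ and $F^{(i)}$ agree almost everywhere on the $i$-blind set, and the maximizers in $h_i(\pm z)$ are unique almost everywhere. For a diffuse algorithm, the simulated gradients are thus almost surely correct too. Lemma 9 finishes the proof. ∎

## 6. Hiding the gradient

We now make an exact first-order oracle behave like a $p$-oracle, for $0<p\le1$. The price is a factor $O(1/p)$ in the Lipschitz constant. Put $\ell=\lambda^{17}\sqrt k$ and add one coordinate, writing $\xi=(X,s)$.

**A staircase.** Take a Poisson process of intensity $1/\theta$ on $\mathbb R$. Define a continuous function $\sigma$ that fixes its points. On each gap, let $\sigma$ have slope $1/p$ on the first fraction $p$ and slope 0 on the rest. Then $\sigma(y)\ge y$. For fixed $y$, the pair $(\sigma(y)-y,\ p\sigma'(y))$ has the law of $(\theta\bar e,B)$. The law of $(\bar e,B)$ depends on neither $y$ nor $\theta$, and $B$ is Bernoulli$(p)$.

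**Smooth noise.** Let $n_0(\xi)$ and the coordinates of a vector field $n(\xi)$ be independent copies of
$$\varepsilon\,e^{-|\xi|^2}\sum_\alpha G_\alpha\,\xi^\alpha/\alpha! ,$$
where the $G_\alpha$ are independent standard Gaussians indexed by multi-indices. The series converges almost surely in the uniform $C^1$ norm. By polynomial interpolation, its values and gradients at distinct points form a nondegenerate Gaussian vector. Choose $\varepsilon$ so that $(n_0,n)$ has $C^1$ norm at most $\gamma/(10\ell)$ with probability $0.99$.

Define
$$\Psi(\xi)=F(X+n(\xi))+n_0(\xi)+\gamma s/2,\qquad f(\xi)=\sigma(\Psi(\xi))-\gamma s/2 .$$
For small $\theta$, with probability at least $0.97$, the following three statements hold.

1. $f$ is $3\ell/p$-Lipschitz.
2. $f(0)-\inf f\le3\lambda^3J$.
3. If $X+n(\xi)$ is steep, then $\xi$ is not $(\rho/3,\gamma/3)$-stationary for $f$.

The first two follow from Lemma 9, from $\sigma(y)\ge y$, and from $\sigma(\Psi(0))-\Psi(0)\to0$ in probability. For the third, let $v$ witness steepness. On $B(\xi,\rho/2)$, the function $\Psi$ is nonincreasing along $(v,1)$. So $f$ has derivative at most $-\gamma/2$ along this vector, whose norm is $\sqrt2$.

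**Lemma 12.** No first-order algorithm making at most $(J-1)q/2-1$ queries finds a $(\rho/3,\gamma/3)$-stationary point with probability $2/3$ for every function satisfying statements 1 and 2.

*Proof.* Suppose one does. Using one extra query, we may assume that its queries $\xi_j$ are distinct, have a fixed number, and include its output. Compare three experiments.

* **Real:** answer using $f$.
* **Independent:** use a fresh independent staircase for each query.
* **Ideal:** return the value $\Psi-\gamma s/2$ and the gradient $p^{-1}B_j\nabla\Psi-(0,\gamma/2)$, with independent Bernoulli$(p)$ variables $B_j$.

The ideal experiment is a $p$-oracle algorithm that queries $X_j+n(\xi_j)$. It is diffuse, because $n(\xi_j)$ is conditionally a nondegenerate Gaussian. For the same reason, in all three experiments, the required gradients exist almost surely.

Condition on $F$, $n$ and the algorithm's seed. At each query, record the staircase output, $\nabla n_0(\xi_j)$ and $B_j$. In the ideal experiment, record $\Psi(\xi_j)$ as the staircase output. The record determines all answers and queries, by a rule that does not depend on $\theta$.

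In the independent experiment, the pairs $(\bar e_j,B_j)$ are i.i.d. and independent of $n_0$. Condition on them too. The density of the record is the joint Gaussian density of the values and gradients of $n_0$ at the queries determined by that record. The parameter $\theta$ enters only through shifts $\theta\bar e_j$ of the values.

As $\theta\to0$, this density converges pointwise to the ideal density. By Scheffé's lemma and dominated convergence, the independent experiment converges to the ideal one in total variation, jointly with $F$ and $n$.

In the ideal experiment, the values $\Psi(\xi_j)$ are almost surely distinct. Hence, with probability tending to 1 in the independent experiment, the intervals $\Psi(\xi_j)\pm\sqrt\theta$ are disjoint. With probability tending to 1, both halves of each interval also contain a point of its Poisson process. On these events the answers depend only on the processes inside these intervals. Restrictions of one Poisson process to disjoint intervals are independent. Revealing them one at a time therefore couples the real and independent experiments with probability tending to 1.

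For small $\theta$, the real experiment has a non-steep point $X_j+n(\xi_j)$ with probability at least $0.97\cdot2/3$. So the ideal experiment has one with probability above $1/2$. This contradicts Lemma 11. ∎

**Proof of Theorem 2.** The upper bounds are Theorem 1, [DDLPY] and [KS]. For the lower bounds, let $J$ be the largest power of 2 not exceeding $M/\lambda^{17}$, and take
$$m=\lfloor d/\lambda^2\rfloor,\qquad k=\big\lfloor\min\{m/\lambda^{22},\ \kappa^2/\lambda^{52}\}\big\rfloor .$$
The construction uses $(R+1)m+2\le d$ coordinates. Let $F$ ignore any others.

For $\mathsf Q_1$, take $p=\lambda^{26}\sqrt k/\kappa\le1$. The normalized parameters in Lemma 12 satisfy
$$\frac{3\ell/p}{\gamma/3}\le\kappa,\qquad\frac{3\lambda^3J}{(\rho/3)(\gamma/3)}\le M .$$
Therefore
$$\mathsf Q_1=\Omega(Jq)=\tilde\Omega\big(M\min\{kd,\ \kappa\sqrt k\}\big)=\tilde\Omega\big(M\min\{\kappa^2,\ \kappa\sqrt d,\ d^2\}\big).$$

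For $\mathsf Q_0$, apply Lemma 11 directly to $F$ with $p=0$, counting the output as a query. Steep points are not $(\rho/3,\gamma/3)$-stationary, so
$$\mathsf Q_0=\tilde\Omega(Jkm)=\tilde\Omega\big(Md\min\{\kappa^2,d\}\big).\qquad∎$$
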